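\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\tom}{\tilde\omega}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\nn}{\mathbf n}
\newcommand{\mc}{\mathcal}
\newcommand{\sa}{\mathsf a}
\newcommand{\sm}{\mathsf m}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{\textbf{KAM for quasi-linear perturbations of mKdV\\ near finite gap solutions of any size}}
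\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{small}
\noindent\textbf{Abstract.}
We prove that most finite gap tori of the periodic mKdV equation persist under small quasi-linear Hamiltonian perturbations. The equation may be focusing or defocusing. The tori may have any size, any mean and any number of gaps, and they may be linearly unstable. We also remove the condition on the tangential sites from the small amplitude theorem of Baldi, Berti and Montalto. The proof combines a Nash--Moser iteration in the original variables with a degeneration of the spectral curve, which shows that the frequencies satisfy no affine relation.
\end{small}

\section{Introduction and main result}

In \cite{BBM} Baldi, Berti and Montalto constructed small quasi-periodic solutions for quasi-linear perturbations of mKdV, under an arithmetic condition on the excited Fourier modes. They asked whether finite gap solutions persist as well. In this paper we give a positive answer, for both signs of the nonlinearity, and we show that the arithmetic condition is superfluous.

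We study, for $x\in\T:=\R/2\pi\Z$, the equation
\begin{equation}\label{eq}
u_t+u_{xxx}+\varsigma\,\pa_x(u^3)=\e\,\pa_x\big[(\pa_uf)(x,u,u_x)-\pa_x\big((\pa_{u_x}f)(x,u,u_x)\big)\big],
\end{equation}
which is focusing for $\varsigma=1$ and defocusing for $\varsigma=-1$. Both sides contain $u_{xxx}$. The equation reads $u_t=\pa_x\nabla H(u)$, where
\[
H(u)=\int_\T\Big(\frac12u_x^2-\frac\varsigma4u^4+\e f(x,u,u_x)\Big)dx .
\]
The mean of $u$ is conserved. On each level set of the mean the symplectic form is $\mc W(h,h'):=\int_\T(\pa_x^{-1}h)h'\,dx$.

For KdV, the persistence of large finite gap tori is due to Kuksin \cite{K} and Kappeler--P\"oschel \cite{KP} for semilinear perturbations, and to Berti--Kappeler--Montalto \cite{BKM} for quasi-linear ones. The last work is the closest to ours. It relies on the pseudo-differential normal form coordinates of \cite{KM}, and its Remark (R2) names the defocusing mKdV as a case where the same result is expected. The Miura map does not reduce \eqref{eq} to that setting, since it preserves neither the locality of the perturbation nor the symplectic form. The KAM results that we know for mKdV concern small solutions. Besides \cite{BBM}, we mention Giuliani \cite{G} for generalized KdV equations with generic sites, and Wu--Yuan \cite{WY} for almost periodic solutions of a semilinear perturbation.

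The focusing equation presents further difficulties. Its Lax operator is not self-adjoint, and only local normal forms are available \cite{KT}. Some of its periodic waves are linearly unstable \cite{AN}. Moreover, a family of tori is not known in advance to be connected to a constant solution, which is where non-degeneracy is usually checked.

To state the results, fix $\kappa$ with $\kappa^2=-\varsigma/2$ and put $w:=\kappa u$. For $\e=0$ the equation becomes $w_t+w_{xxx}=6w^2w_x$.

\begin{definition}\label{def:gap}
Let $\nu\ge1$. A function $u\in C^\infty(\T,\R)$ is a $\nu$-gap potential if there are polynomials $a,b_+,b_-$ in a variable $E$, with coefficients in $C^\infty(\T)$ and with $b_\pm$ monic of degree $\nu$, such that:
\begin{enumerate}
\item $\pa_xb_\pm=\pm2(wb_\pm-a)$ and $\pa_xa=E(b_+-b_-)$;
\item $a,b_\pm$ are real if $\varsigma=-1$, while $\bar a=-a$ and $\bar b_+=b_-$ if $\varsigma=1$;
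\item the polynomial $R(E):=Eb_+b_--a^2$, which does not depend on $x$, has simple roots.
\end{enumerate}
\end{definition}

Every $\nu$-gap potential belongs to a real analytic family of solutions of the unperturbed equation,
\begin{equation}\label{family}
U_0(\ph+\om_0(\xi)t,x;\xi),\qquad \ph\in\T^\nu ,
\end{equation}
which consists of $\nu$-gap potentials with the same mean (Lemma \ref{lem:real}). The parameter $\xi$ ranges over an open subset of $\R^\nu$ and labels the polynomials $R$. We call \eqref{family} a \emph{$\nu$-gap family}.

\begin{theorem}[KAM for finite gap solutions of mKdV]\label{thm:main}
For every $\nu\ge1$ there are $s_*>\bar s>\nu+5$ with the following property. Let $\varsigma=\pm1$ and $f\in C^{s_*}(\T\times\R^2,\R)$. Let \eqref{family} be any $\nu$-gap family and $\Xi$ a compact set of its parameters. Then, for small $\e>0$, there are measurable sets $\Xi_\e\subset\Xi$ with
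\[
\lim_{\e\to0}|\Xi\setminus\Xi_\e|=0
\]
such that for each $\xi\in\Xi_\e$ equation \eqref{eq} has a quasi-periodic solution $U_\e(\om_\e t,x;\xi)$. It has the same mean as $U_0$, the vector $\om_\e$ is diophantine, and
\[
\lim_{\e\to0}\ \sup_{\xi\in\Xi_\e}\big(\|U_\e-U_0\|_{H^{\bar s}(\T^{\nu+1})}+|\om_\e-\om_0|\big)=0 .
\]
If $f\in C^\infty$, then $U_\e\in C^\infty$.

The linearized equation in the normal directions is reducible. It has the same finite number of Floquet exponents off the imaginary axis as the unperturbed one. In particular the solution is linearly stable whenever the unperturbed torus is, and this is always the case for $\varsigma=-1$.
\end{theorem}

Theorem 1.1 of \cite{BBM} assumes that the tangential sites $S^+=\{\bar\jmath_1,\dots,\bar\jmath_\nu\}$ satisfy
\begin{equation}\label{sites}
\frac2{2\nu-1}\sum_{i=1}^\nu\bar\jmath_i^{\,2}\ \notin\ \{j^2+jk+k^2:\ j,k\in\Z,\ |j|,|k|\notin S^+,\ j\ne k\}.
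\end{equation}
This fails, for instance, for $S^+=\{3,15\}$, with $j=10$ and $k=4$.

\begin{theorem}[Arbitrary tangential sites]\label{thm:small}
Theorem 1.1 of \cite{BBM} holds without \eqref{sites}. That is, let $\e=1$, and let $f$ be smooth enough, depending on $\nu$, and vanish to order five at $u=u_x=0$. For every set $S^+$ of $\nu$ positive integers, \eqref{eq} has linearly stable quasi-periodic solutions
\[
u=\sum_{j\in S^+}2\sqrt{\xi_j}\cos(\om_jt+jx)+o(\sqrt{|\xi|}),\qquad
\om_j=j^3+3\varsigma\Big(\xi_j-2\sum_{j'\in S^+}\xi_{j'}\Big)j,
\]
for all $\xi\in\R^\nu_+$ in a set of density one at the origin.
\end{theorem}

Some comments are in order.
\begin{enumerate}
\item For $\varsigma=-1$, Definition \ref{def:gap} describes all $u$ such that the Hill operator $-\pa_{xx}+w^2+w_x$ has $\nu$ open gaps. For $\varsigma=1$ it is the usual requirement that the spectral curve be nonsingular of genus $\nu$. The $1$-gap solutions are periodic travelling waves.
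\item Theorem \ref{thm:main} has no non-degeneracy hypothesis. What is needed is proved in Theorem \ref{thm:ind}. We do not obtain a rate for $|\Xi\setminus\Xi_\e|$.
\item Theorem \ref{thm:small} is not a special case of Theorem \ref{thm:main}, which is not uniform as the tori shrink. It follows from the proof in \cite{BBM} and an arithmetic lemma (section \ref{sec:small}).
\end{enumerate}

Linear stability has the same meaning as in \cite{BBM}. After a quasi-periodic change of variables and of time, the linearized equation becomes
\begin{equation}\label{linear}
\dot\psi=-M_1\eta-M_2v,\qquad \dot\eta=0,\qquad \dot v_j=i\mu_jv_j-(M_3\eta)_j,
\end{equation}
where $\psi,\eta\in\C^\nu$ are the tangential variables and the $M_i$ are quasi-periodic in time. If all the $\mu_j$ are real, then $v$ stays bounded.

We now outline the proof of Theorem \ref{thm:main}.

\medskip\noindent\emph{Non-degeneracy.}
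The tangential and normal frequencies are periods of an Abelian differential $dq$ on the spectral curve. For KdV, relations among them are excluded by a variational formula, see Krichever \cite{Kr} and Bikbaev--Kuksin \cite{BK}. For mKdV this formula has an extra term, proportional to the total wave number $n$ of the relation. Our main new step is to show that $n=0$. We continue the relation analytically along the complex isoperiodic deformations of Grinevich--Schmidt \cite{GS}, up to a soliton limit where it can be computed. The path is built by cutting and pasting flat surfaces, a technique used for Pell--Abel equations in \cite{BG}. The argument ignores the real structure, so it applies to all families at once.

\medskip\noindent\emph{Reduction of the linearized operator.}
We use no Birkhoff coordinates, so the linearized operator is a differential operator. We first normalize its leading terms with the transformations of \cite{Airy}. Only then do we pass to the basis of squared eigenfunctions, which Kuksin \cite{K} used for KdV. Tangential and normal directions are separated by means of the approximate kernel of the operator, as in \cite{BB,LGJV}.

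\medskip\noindent\emph{The iteration.}
Each step improves both the torus and the diagonalization of the normal operator. The frequency vector is an unknown, and the measure estimate follows degenerate KAM theory \cite{R,BaBM}.

\paragraph{Notation.} We write $\la l\ra:=\max(1,|l|)$, and $\la g\ra$ for the average of a function $g$ over $\ph$. The projection onto functions with zero $x$-mean is $\pi_0$. The bracket $(\cdot,\cdot)$ is the bilinear $L^2(\T_x)$ pairing. As an operator, $\pa_xb$ means $h\mapsto(bh)_x$.

\section{Functional setting}\label{sec:setting}

Fix $s_0:=\nu+2$, $r:=\nu+3$, $\tau:=(\nu+2)^2$ and $\gamma\in(0,1)$. Constants may depend on $\gamma$, except in the measure estimate \eqref{measure}. The letter $\sigma$ denotes a loss of derivatives which depends only on $\nu$. Estimates are stated for all $s\ge s_0$ when $f\in C^\infty$. If $f\in C^{s_*}$ they hold for $s\le s_*-\sigma$. This suffices, because the existence proof only uses indices below a bound depending on $\nu$.

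\paragraph{Norms.}
For functions $h(\ph,x;\xi)$, and for families of operators $A(\ph;\xi)$ acting on functions with zero $x$-mean, with Fourier matrix $A_j^k(l)$, we set
\[
\|h\|_s:=\sum_{|\alpha|\le r}\|\pa_\xi^\alpha h\|_{H^s(\T^{\nu+1})},\qquad
|A|_s:=\sum_{|\alpha|\le r}\Big(\sum_{l,d}\la l,d\ra^{2s}\sup_{j-k=d}|\pa^\alpha_\xi A_j^k(l)|^2\Big)^{1/2}.
\]
These norms are evaluated at a given $\xi$, and all constants are uniform in $\xi$. They satisfy the usual interpolation inequalities and (see \cite{Airy}, section 2)
\[
|AB|_s\le C_s(|A|_s|B|_{s_0}+|A|_{s_0}|B|_s),\qquad \|Ah\|_s\le C_s(|A|_s\|h\|_{s_0}+|A|_{s_0}\|h\|_s).
\]
If $|A|_{s_0}$ is small, then $|(I+A)^{-1}-I|_s\le C_s|A|_s$. Multiplication by $b$ has norm at most $C\|b\|_s$. The operator $h\mapsto(h,g)g'$ has norm at most $C_s(\|g\|_s\|g'\|_{s_0}+\|g\|_{s_0}\|g'\|_s)$. Also $|[\pa_x,A]|_s+|\pa_\ph A|_s\le C|A|_{s+1}$. We denote by $\Pi_N$ the truncation to $|l|,|j|\le N$ for functions, and to $|l|,|j-k|\le N$ for matrices.

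\paragraph{The cohomological equation.}
Let $\chi_0$ be smooth, equal to $0$ on $[-\frac14,\frac14]$ and to $1$ outside $(-\frac12,\frac12)$. For every $\om$, let $\mc D_\om^{-1}$ be the Fourier multiplier $\chi_0(\gamma^{-1}\la l\ra^\tau\om\cdot l)/(i\om\cdot l)$, and define $\Pi_\om$ by
\[
\om\cdot\pa_\ph\,\mc D_\om^{-1}g=g-\la g\ra-\Pi_\om g .
\]
Both operators are smooth in $\om$, with a fixed loss of derivatives. If
\begin{equation}\label{dioN}
|\om\cdot l|>\tfrac12\gamma\la l\ra^{-\tau}\qquad\text{for }0<|l|\le N,
\end{equation}
then $\|\Pi_\om g\|_s\le C_{s,b}N^{-b}\|g\|_{s+b+\sigma}$ for all $b\ge0$.

\paragraph{Small maps.}
Our unknown is $Z=(U-U_0,\om-\om_0)$, where $U-U_0$ is real and has zero $x$-mean. We call a function $T$ of $(\e,Z)$ \emph{small} if, whenever $\e$, $\|Z\|_{s_0+\sigma}$ and $\|\hat Z\|_{s_0+\sigma}$ are below a fixed threshold,
\begin{gather*}
\|T(Z)\|_s\le C_s(\e+\|Z\|_{s+\sigma}),\\
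\|T(Z+\hat Z)-T(Z)\|_s\le C_s\big(\|\hat Z\|_{s+\sigma}+\|Z\|_{s+\sigma}\|\hat Z\|_{s_0+\sigma}\big).
\end{gather*}
For matrices we use $|\cdot|_s$ on the left. Products, derivatives, composition of functions, inversion of diffeomorphisms close to the identity, and $\mc D_\om^{-1}$ are smooth tame operations (\cite{Ham}, Part II.2; \cite{Airy}, Appendix). Hence any expression built from $Z$, $\e f$ and fixed smooth functions by finitely many of these operations is small, provided it vanishes at $(\e,Z)=(0,0)$.

We shall also need R\"ussmann's lemma (\cite{R}, Theorem 17.1). The complex valued case follows by applying it locally to the real or the imaginary part.

\begin{lemma}\label{lem:Russ}
Let $g$ be a function on a ball, with $\|g\|_{C^{r}}\le C$ and $\max_{|\alpha|\le r-1}|\pa^\alpha g|\ge c>0$ at every point. Then $|\{|g|\le\delta\}|\le C'\delta^{1/(r-1)}$, where $C'$ depends only on $c$, $C$, $r$ and the ball.
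\end{lemma}

\section{Finite gap tori}\label{sec:tori}

Let $R$ be a monic polynomial with $2\nu+1$ simple roots $E_m$. Let $\Gamma$ be the curve $y^2=R(E)$, with involution $\iota(E,y)=(E,-y)$, and let $k=\sqrt E$ near $\infty$, with $y\sim k^{2\nu+1}$. Choose a canonical basis of cycles $\mathfrak a_i,\mathfrak b_i$. Let $dp$ and $dq$ be the differentials with zero $\mathfrak a$-periods and a single pole, at $\infty$, where
\[
p=k+O(k^{-1}),\qquad q=4k^3+O(k^{-1}).
\]
They are odd under $\iota$. Put $\nn_i:=\oint_{\mathfrak b_i}dp$ and $\om_i:=\oint_{\mathfrak b_i}dq$. Let $\theta$ be the $2\pi$-periodic theta function and $\mathsf A$ the corresponding Abel map, based at $\infty$. By the theorem of Its and Matveev (\cite{IM}; \cite{GH}, Chapter 1), for $z\in\C^\nu$ the function
\begin{equation}\label{BA}
\phi(P)=e^{ixp(P)+itq(P)}\,\frac{\theta(\mathsf A(P)+z+\nn x+\om t)}{\theta(z+\nn x+\om t)},\qquad P\in\Gamma,
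\end{equation}
solves
\begin{equation}\label{Lax}
-\phi_{xx}+V\phi=E\phi,\qquad \phi_t=(4E+2V)\phi_x-V_x\phi,
\end{equation}
where $V=-2\pa_{xx}\log\theta(z+\nn x+\om t)+\text{const}$. Let $P_*$ be a point above $E=0$. Then $w:=\pa_x\log\phi(P_*)$ satisfies $V=w^2+w_x$ and $w_t=(2Vw-V_x)_x$, which is the mKdV equation.

\subsection{Isoperiodic deformations}

Fix $\nn\in\Z^\nu$, and let $\mc Y$ be the set of curves, with a basis of cycles, having this wave vector. On them $p$ is defined modulo $\Z$. Let $\mc X$ be the set of curves in $\mc Y$, with a point $P_*$ above $E=0$, which satisfy one fixed condition among
\[
\text{(I)}\ \ R(0)=0;\qquad\qquad\text{(II)}\ \ R(0)\ne0\ \text{ and }\ p(P_*)=p_*\bmod\Z,
\]
where $p_*$ is a given constant. Write $dp=Q(E)\,dE/(2y)$, with $Q$ monic of degree $\nu$.

\begin{lemma}\label{lem:X}
$\mc X$ is a complex manifold of dimension $\nu$. Outside a nowhere dense analytic subset, $Q$ has simple roots, different from $0$ and from the $E_m$. There the values $h_i=p(\zeta_i)$ at the zeros $\zeta_i,\iota\zeta_i$ of $dp$ are local coordinates.
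\end{lemma}

\begin{proof}
Let $\delta$ be a variation of the roots $E_m$ with $\delta\nn=0$. Then $\delta p$, taken at fixed $E$, is an odd meromorphic function. It vanishes at $\infty$ and has at most simple poles at the branch points. Hence
\begin{equation}\label{tangent}
\delta p=c(E)/y,\qquad\deg c\le\nu,\qquad c(E_m)=-\tfrac12Q(E_m)\,\delta E_m .
\end{equation}
The solutions $(c,\delta E)$ of the last two conditions form a space of dimension $\nu+1$, whatever the number of common roots of $Q$ and $R$. Therefore $R\mapsto\nn$ is a submersion, $\mc Y$ is a manifold of dimension $\nu+1$, and every solution is a tangent vector.

Near a generic point of $\mc Y$ the roots of $QR$ have constant multiplicities. If $Q(E_m)=0$ there, we may take $c=0$ and $\delta E_m\ne0$. This is impossible: $p-p(E_m)$ vanishes at $E_m$ to a constant order, so $\delta E_m\ne0$ forces $\delta p\ne0$. Thus $Q$ and $R$ are coprime and $c$ is arbitrary. A multiple root of $Q$ would be a root of $(c/y)'$ for every $c$, so there is none.

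The shift $R(E)\mapsto R(E+s)$ acts on $\mc Y$, with $c=Q/2$, and preserves these properties. In case (I), $\mc X$ is a hypersurface transverse to the shift. In case (II) it is a smooth hypersurface, because some tangent vector has $c(0)\neq0$. It is transverse to the shift where $Q(0)\ne0$. This holds on a dense set, since otherwise an open piece of $\mc X$ would be shift invariant and $Q$ would vanish identically. Finally, at generic points the tangent space of $\mc X$ is $\{c(0)=0\}$, and $\delta h_i=(c/y)(\zeta_i)$.
\end{proof}

\begin{lemma}\label{lem:real}
Every $\nu$-gap potential belongs to a real analytic family \eqref{family} with constant mean. It is given by $\kappa U_0=\pa_x\log\phi(P_*)$ with $z=z_0(\xi)+\ph$, and $\theta$ does not vanish on this real torus. The parameters $\xi$ are real coordinates on a totally real $\nu$-dimensional submanifold of $\mc X$, and $\ph\mapsto U_0(\ph,\cdot)$ is an immersion.
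\end{lemma}

\begin{proof}
Let $P_*$ be the point where $E=0$ and $iy=a(0)$, and put $V=w^2+w_x$. Eliminating $a$ and $b_-$ gives
\[
R=(E-V)b_+^2+\tfrac12b_+\pa_{xx}b_+-\tfrac14(\pa_xb_+)^2 .
\]
So $V$ is a finite gap KdV potential with curve $\Gamma$. Its function \eqref{BA} has $\phi_x/\phi=(iy+\frac12\pa_xb_+)/b_+$ (see \cite{GH}), and this equals $w$ at $P_*$.

We use Jacobi's description of the Jacobian $J$ (\cite{Mum}, Chapter IIIa). The function $(iy-a)/b_+$ has divisor $P_*+D_--D_+-\infty$, where $D_\pm=\{b_\pm=0,\ iy=\mp a\}$. The class of $D_+$ identifies the triples $(a,b_+,b_-)$ having given $R$ and $a(0)$ with the open set
\[
J'=\{z\in J:\ \theta(z)\,\theta(z+\mathsf A(P_*))\ne0\}.
\]
Bounded sets of triples are relatively compact in $J'$. The coefficients of a triple are differential polynomials in $w$, which gives the immersion property.

Let $\rho(E,y)=(\bar E,-\bar y)$. The reality condition says that $D_+=\rho D_+$ if $\varsigma=-1$, and that $D_+=\rho D_-$ if $\varsigma=1$. In both cases it describes the fixed points of an affine antiholomorphic involution of $J$ with linear part $\rho_*$. Since $\rho$ reverses the intersection form, the cycles fixed by $\rho_*$ form a primitive Lagrangian lattice. We choose the $\mathfrak a_i$ as a basis of it. Then $\nn$ and $\om$ are real, and the fixed component through our potential is a torus $z_0+\R^\nu$. Periodicity in $x$ gives $\nn\in\Z^\nu$.

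This torus lies in $J'$, because the triples on it are bounded. For $\varsigma=1$ this follows from $R=E|b_+|^2+|a|^2$ for $E>0$. For $\varsigma=-1$ the roots of $b_\pm$ are confined to the gaps of the Hill operator, and $a^2=Eb_+b_--R$.

The torus persists analytically for nearby real curves, with $P_*$ continued so that $a(0)/\kappa$ stays real. The average of $u$ over it equals $i\kappa^{-1}(p(P_*)+\mathbf m\cdot\nn)$, with a fixed winding vector $\mathbf m\in\Z^\nu$. This average and $\nn$ are real. So $\mc X$ is defined by independent real equations, its real points form a manifold of dimension $\nu$, and the mean is constant on it.
\end{proof}

\subsection{Normal frequencies}

The Hill discriminant of $V$ is $\Delta(E)=2\cos2\pi p$. Consider a point of $\mc X$ which is generic in the sense of Lemma \ref{lem:X} and has $2h_i\notin\Z$ for all $i$. Then the $E_m$ are simple roots of $\Delta^2-4$, and all its other roots are double. By Rouch\'e's theorem there are $2N+1$ roots in $|E|<\frac14(N+\frac12)^2$, for $N$ large. Hence we can label the points of $\Gamma$ above the double roots as $P_j$, $|j|>\nu$, in such a way that $P_{-j}=\iota P_j$, and $2p(P_j)=j$ for large $|j|$. We define
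\[
\Omega_j:=2q(P_j)=\int_{P_{-j}}^{P_j}dq,\qquad \Omega_{-j}=-\Omega_j,\qquad\Omega_0:=0 .
\]
A different path changes $\Omega_j$ by an element of $\om\cdot\Z^\nu$. At infinity $E=p^2+M+O(p^{-2})$ for a constant $M$, so that
\begin{equation}\label{asym}
q=4p^3+6Mp+O(p^{-1}),\qquad \Omega_j=j^3+6Mj+O(j^{-1}).
\end{equation}
The expansion of $\Omega_j$ is locally uniform on $\mc X$, hence it can be differentiated in $\xi$.

If $\varsigma=-1$, all the $\Omega_j$ are real. Indeed, \eqref{Lax} gives $\phi_t=(-4\pa_x^3+6V\pa_x+3V_x)\phi$, and this flow preserves the $L^2$ norm of $\phi(P_j)$ when $V$ is real.

\section{Non-degeneracy of the frequencies}\label{sec:nondeg}

\begin{theorem}\label{thm:ind}
On any $\nu$-gap family, near any point where the $P_j$ are defined, the functions
\[
1,\quad\om_1,\dots,\om_\nu,\quad\Omega_{\nu+1},\ \Omega_{\nu+2},\dots
\]
are linearly independent over $\C$.
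\end{theorem}

Suppose the contrary. Then there is a nontrivial finite chain $\mathfrak c=\sum l_i\mathfrak b_i+\sum_{j>\nu}\alpha_j[P_{-j},P_j]$, with complex coefficients, such that
\[
\Theta:=\int_{\mathfrak c}dq
\]
is constant on an open subset of the family, and hence on an open subset of $\mc X$. We call $P_*$, $\iota P_*$ and the endpoints of $\mathfrak c$ the \emph{marked points}. By analytic continuation, $\Theta$ stays constant along any path in $\mc X$ on which the marked points avoid the zeros of $dp$. The number
\[
n:=\int_{\mathfrak c}dp
\]
is constant too. We first prove that $n=0$.

\subsection{Deformation of the spectral curve}

The differential $dp$ gives $\Gamma\setminus\{\infty\}$ a flat structure, and $\im p$ is a single valued odd function. The flat surface, its involution and $P_*$ determine $E$, through $E=p^2+O(1)$ and $E(P_*)=0$. So a continuous cut and paste deformation gives a path in $\mc X$, provided it respects the involution, the pole, the periods of $dp$ and the value $p(P_*)$.

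\begin{lemma}\label{lem:deform}
Starting from a generic point of $\mc X$ we can reach, by a path on which the marked points avoid the zeros of $dp$, a curve with the following property. For some $c_0>0$ the set $\{|\im p|\le c_0\}$ is the disjoint union of a flat strip $\Sigma$ and of a compact surface $B$, bounded by two circles exchanged by $\iota$. Its interior contains the marked points and all zeros of $dp$ except one pair $\zeta,\iota\zeta$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:X} we may assume that $\im h_i\ne0$ and $\re h_i\ne\pm\re p(P_*)$ modulo $\Z$. The set $\{\im p=0\}$ is then a smooth curve containing the finite branch points. It consists of one line and some circles.

Each circle is invariant under $\iota$. Otherwise it would project onto a Jordan curve in the $E$-plane, and the subharmonic function $|\im p|$ would vanish inside it. Since $\iota$ reverses $dp$, it has one fixed point on the line and two on each circle. So there are $\nu$ circles, with lengths $m_1,\dots,m_\nu\in\mathbb N$.

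The function $E$ is injective on $\Gamma^+=\{\im p>0\}$, so $\Gamma^+$ is a planar domain. Attach to its boundary a flat half-plane and $\nu$ flat half-cylinders. We obtain a punctured sphere, on which $dp$ has one double pole and $\nu$ simple poles. In a suitable coordinate $z$,
\begin{equation}\label{model}
p=z+\frac i{2\pi}\sum_{j=1}^\nu m_j\log(z-z_j)\pmod\Z .
\end{equation}

Conversely, take distinct points $z_j$ such that all critical values of \eqref{model} have positive imaginary part. Then $\{\im p>0\}$ is bounded by a line and $\nu$ circles. Glue it to a second copy, on which $p$ is replaced by $-p$, by reflecting each boundary component in a point where $2p\in\Z$. If these points are continued from the initial curve, every path of such configurations gives a path in $\mc X$.

The translation $z_j\mapsto z_j+it$ raises all critical values by $t$. By our choice of $\re h_i$, no zero meets $P_*$ during this motion. After a large translation we can therefore follow any given path of configurations, keeping the critical values above $|\im p(P_*)|+1$. We follow the path which contracts the points $z_j$ by a small factor $\delta$.

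Up to the translation, \eqref{model} converges as $\delta\to0$ to $z+\frac{im}{2\pi}\log z$, where $m:=\sum m_j$. One critical point tends to $-im/2\pi$. The others are $O(\delta)$, and the imaginary parts of their critical values tend to $-\infty$. So for $\delta$ small there is a level $c_0$ such that $\{\im p\le c_0\}$ consists of a half-plane without critical points and of a disc containing all the $z_j$ and $\nu-1$ critical points. This gives the stated structure.
\end{proof}

\subsection{The soliton limit}

\begin{lemma}\label{lem:n0}
If $\Theta$ is constant, then $n=0$.
\end{lemma}

\begin{proof}
Cut the curve of Lemma \ref{lem:deform} along $\im p=\pm c_0$, and insert flat bands of height $t$. This gives a path $\Gamma_t$ in $\mc X$. The pieces $\Sigma$ and $B$ do not change, and the zero $\zeta$ with $\im p(\zeta)>0$ has $p(\zeta)=\text{const}+it$. We compute $\Theta$ as $t\to+\infty$.

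\emph{A coordinate outside $B$.} Replace $B$ by two half-cylinders. The result is a sphere with an involution. In a suitable odd coordinate $\lambda$,
\begin{equation}\label{bulk}
dp=d\lambda+\frac{im}{2\pi}\,d\log\frac{\lambda-\lambda_1}{\lambda+\lambda_1},
\end{equation}
where $\lambda_1=\lambda_1(t)$ is the end of the cylinder attached to the upper circle. The zeros of $dp$ are given by $\lambda^2=\lambda_1^2-im\lambda_1/\pi$. At these zeros $\im p$ is bounded when $\lambda_1$ is bounded, so $\lambda_1\to\infty$.

Near $\lambda_1$ the form \eqref{bulk} converges to $dz+\frac{im}{2\pi}dz/z$, with $z=\lambda-\lambda_1$. Hence the cylinder below $\zeta$ is a disc of bounded size around $\lambda_1$, with $\zeta$ on its boundary. It follows that $\frac{d}{d\lambda_1}p(\zeta)=\lambda(\zeta)/\lambda_1\to1$, so $\lambda_1\sim it$.

Fix two collars of height one adjacent to $B$. They lie at depth $t+O(1)$ in the cylinders. By Schwarz's lemma, on the collars
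\begin{equation}\label{collar}
\lambda^2-\lambda_1^2=O(e^{-ct})
\end{equation}
for some $c>0$, together with its derivatives in $p$.

\emph{Approximation of $E$ and $dq$.} Let $\chi$ be a fixed even cut-off function, equal to $0$ on $B$ and to $1$ beyond the collars. On $\Gamma_t$ put
\[
\tilde E:=\lambda_1^2+\chi(\lambda^2-\lambda_1^2),\qquad Y:=4\chi\lambda(\lambda^2-\lambda_1^2),\qquad e:=(E-\tilde E)(\infty).
\]
At infinity $p=\lambda+O(\lambda^{-1})$ and $q=4\lambda^3+6e\lambda+O(\lambda^{-1})$. Therefore the forms
\[
\vartheta_1:=d(E-\tilde E),\qquad\vartheta_2:=dq-(4\lambda_1^2+6e)\,dp-dY
\]
are smooth and closed on the whole of $\Gamma_t$, and have zero $\mathfrak a$-periods. Riemann's bilinear relations give $\int\vartheta_i\wedge\bar\vartheta_i=0$, that is, $\|\vartheta_i^{1,0}\|_{L^2}=\|\vartheta_i^{0,1}\|_{L^2}$. The $(0,1)$-parts are supported in the collars, and are exponentially small by \eqref{collar}. So $\|\vartheta_i\|_{L^2}$ is exponentially small.

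By interior estimates for $\bar\pa$, the same is true of the integrals of $\vartheta_i$ along paths of flat length $O(t)$ which stay at a fixed distance from the zeros of $dp$. The chain $\mathfrak c$ consists of such paths, and another one joins $P_*$ to the circle $|\lambda|=4|\lambda_1|$. From that circle to $\infty$ we use that $\vartheta_1$ is holomorphic on $|\lambda|>2|\lambda_1|$. Since $E(P_*)=0$, we get $e=-\tilde E(P_*)+o(1)$, and
\begin{equation}\label{Theta}
\Theta=\big(4\lambda_1^2-6\tilde E(P_*)\big)n+2\sum_j\alpha_jY(P_j)+o(1).
\end{equation}

\emph{The marked points.} On $B$ we have $Y=0$ and $\tilde E=\lambda_1^2$. A marked point in $\Sigma$ has a fixed flat coordinate $s$, measured from the branch point $\lambda=0$. By \eqref{bulk}, $s=\lambda-\frac{im}{\pi\lambda_1}\lambda+O(t^{-3})$. So at such a point
\[
\tilde E=O(1),\qquad Y=-4s\lambda_1^2-\frac{4im}\pi s\lambda_1+O(1).
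\]
Put $\mathsf s:=2\sum_{P_j\in\Sigma}\alpha_js(P_j)$. Then \eqref{Theta} becomes
\[
\Theta=(c_*n-4\mathsf s)\lambda_1^2-\frac{4im}\pi\,\mathsf s\,\lambda_1+O(1),\qquad
c_*=\begin{cases}4&\text{if }P_*\in\Sigma,\\-2&\text{if }P_*\in B.\end{cases}
\]
Since $\Theta$ is constant and $\lambda_1\to\infty$, both coefficients vanish. Hence $\mathsf s=0$ and $n=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ind}}

We return to a generic point of $\mc X$. Put $q^0:=q-6Mp$, so that $q^0=4p^3+O(p^{-1})$ by \eqref{asym}. Since $n=0$, we have $\Theta=\int_{\mathfrak c}dq^0$. Let $\beta$ be the differential dual to $\mathfrak c$. It has $\mathfrak a$-periods $l_i$, and simple poles at the $P_{\pm j}$ with residues $\pm\alpha_j/2\pi i$. It is odd and nonzero.

Let a dot denote the derivative with respect to the coordinate $h=h_1$, at fixed $p$. Near $\zeta_1$, a primitive of $dq^0$ or of $\beta$ has an expansion $\sum_{m\ge0}c_m(p-h)^{m/2}$. Its derivative has polar part $-\frac12c_1(p-h)^{-1/2}$. Away from $\zeta_1$ and $\iota\zeta_1$, the differentials $d\dot q^0$ and $\dot\beta$ are holomorphic, including at $\infty$ and at the marked points. Their $\mathfrak a$-periods vanish. The reciprocity law gives
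\[
0=\dot\Theta=\pm2\pi i\sum_{\zeta_1,\,\iota\zeta_1}\operatorname{Res}(\dot q^0\beta)=C\,c_1(dq^0)\,c_1(\beta),\qquad C\ne0 ,
\]
because the two residues are equal. So $c_1$ vanishes identically for one of the differentials $dq^0$, $\beta$. Call it $\beta'$.

Then $\dot\beta'$ is holomorphic with zero $\mathfrak a$-periods, hence zero. In the expansion this says that $\frac m2c_m=\dot c_{m-2}$ for $m\ge3$. So all odd coefficients vanish, and $g:=\beta'/dp$ is a meromorphic function of $p$ near $\zeta_1$. Its behaviour at $\infty$ shows that $g$ is not constant.

Consider the field of meromorphic functions on $\Gamma$ whose germ at $\zeta_1$ is a meromorphic function of $p$. It contains $g$ and $dg/dp$, but not $E$. So it is the pull-back of the function field of a curve under a covering of degree $d\ge2$, and $dp=dg/(dg/dp)$ is the pull-back of a differential. Since $dp$ has only one pole, the covering is totally ramified at $\infty$. If $\mu$ is the order of the pole downstairs, then $2=d(\mu-1)+1$. This is impossible for $d\ge2$. \qed

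\section{The linearized operator at a finite gap torus}\label{sec:frame}

The unperturbed linearized operator is
\[
\mc L_0:=\om_0\cdot\pa_\ph+\pa_x^3+\pa_xb_0,\qquad b_0:=3\varsigma U_0^2=-6w^2 .
\]
By \eqref{Lax}, $\phi^2$ solves the adjoint of the linearized KdV equation. Transposing the linearized Miura identity, we find that $(\pa_x-2w)\phi^2$ solves the adjoint of the linearized mKdV equation. So its $x$-derivative solves the linearized mKdV equation. Put $\tilde\phi:=\phi_x-w\phi$, which satisfies $\tilde\phi_x=-E\phi-w\tilde\phi$, and define
\[
h_j(\ph,x):=-\frac1{2E}\pa_x(\phi\tilde\phi)=\frac12\Big(\phi^2-\frac{\tilde\phi^2}E\Big)\qquad\text{at }P=P_j,\ t=0 .
\]
Then $h_j$ is periodic, has zero $x$-mean, and $\mc L_0h_j=-i\Omega_jh_j$. It is not identically zero, since $\tilde\phi^2=E\phi^2$ would force $w$ to be constant.

Away from a null set of parameters, $E(P_j)$ is either nonzero or locally identically zero. In the latter case $\{P_j,P_{-j}\}=\{P_*,\iota P_*\}$. At $P_*$ the formula still makes sense and gives $\phi^2/2$. At $\iota P_*$ we omit the factor $-1/2E$ and get $\tilde\phi^2\not\equiv0$.

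Define $\Phi_0(\ph)$, on functions with zero mean, by
\[
\Phi_0e^{ijx}:=\pa_{\ph_j}U_0,\quad\Phi_0e^{-ijx}:=\pa_{\xi_j}U_0\quad(1\le j\le\nu),\qquad\Phi_0e^{ijx}:=h_j\quad(|j|>\nu).
\]
We denote the three groups of Fourier coefficients by $\psi\in\C^\nu$, $\eta\in\C^\nu$ and $v=(v_j)_{|j|>\nu}$. Then
\begin{equation}\label{N0}
\mc L_0\Phi_0=\Phi_0(\om_0\cdot\pa_\ph+\mc N_0),\qquad\mc N_0(\psi,\eta,v):=\big(-(\pa_\xi\om_0)\eta,\ 0,\ (-i\Omega_jv_j)_j\big).
\end{equation}
From now on $j,k$ range over $\{|j|>\nu\}\cup\{0\}$ in all small divisors. A triple $(l,j,k)$ is \emph{nontrivial} if $L_{ljk}:=|l|+|j^3-k^3|\ne0$.

\begin{lemma}\label{lem:frame}
Almost every parameter $\xi_0$ has a neighbourhood on which the following holds.
\begin{enumerate}
\item[(i)] $\Phi_0$ is invertible, and $|\Phi_0^{\pm1}|_s\le C_s$ for all $s$.
\item[(ii)] $\mc W(\pa_\ph U_0,\Phi_0(\psi,\eta,v))=\mathsf C\eta$, where the matrix $\mathsf C(\xi)$ is invertible and independent of $\ph$.
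\item[(iii)] Each $\Omega_j$, $|j|>\nu$, is either nowhere real, or real with $|\mc W(h_j,\bar h_j)|\ge c/|j|$. The first case occurs for finitely many $j$.
\item[(iv)] For all nontrivial triples,
$\displaystyle\max_{|\alpha|\le\nu+2}|\pa_\xi^\alpha(\om_0\cdot l-\Omega_j+\Omega_k)|\ge cL_{ljk}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{thm:ind}, almost every $\xi$ is non-resonant, meaning that $\om_0\cdot l-\Omega_j+\Omega_k\ne0$ for all nontrivial triples. We take $\xi_0$ non-resonant and generic in the sense of section \ref{sec:tori}.

(i) By \eqref{BA}, for large $|j|$ the function $e^{-ijx}h_j$ is analytic in $(\ph,x,\xi,1/j)$ and equals $1$ at $1/j=0$. So $\Phi_0=I+K$ with $|K\pa_x|_s\le C_s$. Hence $\Phi_0(\ph)$ is Fredholm of index zero on $L^2$, and its kernel consists of smooth functions. Let $(\psi,\eta,v)$ be in the kernel at $\xi_0$. Then
\[
\Phi_0(\ph+\om_0t)\big(\psi+t(\pa_\xi\om_0)\eta,\ \eta,\ (e^{i\Omega_jt}v_j)_j\big)
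\]
solves the linearized equation with zero initial datum, so it vanishes for all $t$. It is an absolutely convergent series of exponentials in $t$, up to a term linear in $t$. The exponents are distinct and have finitely many different real parts. Hence $v=0$, and $\psi\cdot\pa_\ph U_0+\eta\cdot\pa_\xi U_0$ vanishes identically.

It follows that $\eta\cdot\pa_\xi\Delta=0$, so $\eta=0$ by \eqref{tangent}. Then $\psi=0$ by Lemma \ref{lem:real}. Thus $\Phi_0(\ph)$ is invertible for all $\ph$, at $\xi_0$ and nearby.

To bound the inverse, split $K=K_1+K_2$, where $K_2$ contains finitely many columns and $|K_1|_{s_0}$ is small. We invert $I+K_1$ by a Neumann series. What remains is the inversion of a finite matrix which is smooth in $(\ph,\xi)$.

(ii) The linearized flow preserves $\mc W$. So $\mc W(\pa_{\ph_i}U_0,h_j)$ is annihilated by $\om_0\cdot\pa_\ph+i\Omega_j$, and it vanishes. Similarly $\mc W(\pa_{\ph_i}U_0,\pa_{\ph_j}U_0)$ is constant in $\ph$. Its average is both symmetric and antisymmetric in $i,j$, so it vanishes. Then $\mathsf C$ is constant in $\ph$. All this holds at non-resonant parameters, and at the others by continuity. The matrix $\mathsf C$ is invertible because $\mc W$ is non-degenerate and $\Phi_0$ is onto.

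(iii) If $\mc W(h_j,\bar h_j)\ne0$ everywhere on the torus, then conservation of $\mc W$ shows that $\Omega_j$ is real. For large $|j|$ this pairing is $\frac{2\pi}{ij}(1+O(1/j))$. If $\Omega_j(\xi_0)$ is real, the argument in (ii) shows that $\bar h_j$ is $\mc W$-orthogonal to all columns of $\Phi_0$ except $h_j$. So $\mc W(h_j,\bar h_j)$ is a nonzero constant at $\xi_0$. It remains to shrink the neighbourhood finitely many times.

(iv) By the generalized Wronskian criterion, $m$ linearly independent analytic functions have linearly independent $(m-1)$-jets outside a null set. So we may assume that the $(\nu+2)$-jets at $\xi_0$ of $1,\om_{0,1},\dots,\om_{0,\nu},\Omega_j,\Omega_k$ are independent, for all $j>k>\nu$.

By \eqref{asym}, the functions $(\om_0\cdot l-\Omega_j+\Omega_k)/L_{ljk}$ form a relatively compact set in $C^r$. Its other limit points are of the form $\om_0\cdot\bar l+\bar c$ with $|\bar l|+|\bar c|=1$. Every element of the closure has a nonzero $(\nu+2)$-jet at $\xi_0$. Compactness gives (iv) near $\xi_0$.
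\end{proof}

We fix a closed ball $\Xi_0$ centred at $\xi_0$ such that the lemma holds on the ball of twice the radius.

\section{Reduction of the linearized operator}\label{sec:red}

We look for zeros of
\[
F(Z):=\om\cdot\pa_\ph U-\pa_x\nabla H(U),\qquad Z=(U-U_0,\om-\om_0).
\]
Its derivative is $(\hat U,\hat\om)\mapsto\mc L\hat U+\hat\om\cdot\pa_\ph U$, where
\begin{gather*}
\mc L=\om\cdot\pa_\ph+\pa_x(\pa_xa_1\pa_x+a_0),\\
a_1=1+\e f_{u_xu_x},\qquad a_0=3\varsigma U^2-\e\big(f_{uu}-(f_{uu_x})_x\big).
\end{gather*}
The functions $a_1-1$ and $a_0-b_0$ are small in the sense of section \ref{sec:setting}.

\begin{proposition}\label{prop:red}
Let $\e+\|Z\|_{s_0+\sigma}$ be small enough. There are invertible operators $\mc B_1,\mc B_2$ and real numbers $m_3,m_1$ such that, with $\tom:=\om/m_3$ and in the coordinates $(\psi,\eta,v)$,
\begin{equation}\label{triang}
\mc B_1^{-1}\mc L\mc B_2=\tom\cdot\pa_\ph+\begin{pmatrix}0&M_1&M_2\\0&0&0\\0&M_3&\operatorname{diag}(-i\Omega_j+im_1j)+\mc R\end{pmatrix}+\mc E .
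\end{equation}
Moreover:
\begin{enumerate}
\item[(i)] $m_3-1$, $m_1$ and the matrix $\mc R$ are small, $|M_i|_s\le C_s(1+\|Z\|_{s+\sigma})$, and
\[
\|\mc B_i^{\pm1}h\|_s\le C_s\big(\|h\|_{s+\sigma}+\|Z\|_{s+\sigma}\|h\|_{s_0+\sigma}\big).
\]
\item[(ii)] $\mc B_1^{-1}(\hat\om\cdot\pa_\ph U)=(\varrho\hat\om,0,0)$, where $\varrho(\ph)-1$ is small.
\item[(iii)] Assume \eqref{dioN} and $\|Z\|_{s+\sigma}\le1$. For $b\ge0$ put
$\mathfrak e:=\|F\|_{s+\sigma}+N^{-b}(1+\|Z\|_{s+b+\sigma})$. Then
\[
\|\mc Eh\|_s\le C_{s,b}\,\mathfrak e\,\|h\|_{s+\sigma},\qquad
\big\|\la(\mc B_1^{-1}F)_\eta\ra\big\|_s\le C_{s,b}\,\mathfrak e\,\|F\|_{s+\sigma}.
\]
If $F=0$ and \eqref{dioN} holds for all $N$, then $\mc E=0$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of the section. The transformations of sections \ref{s1}--\ref{s3} are those of \cite{Airy,BBM}.

\subsection{Space and time reduction at the third order}\label{s1}

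Define
\[
b_3(\ph):=\Big(\frac1{2\pi}\int_\T a_1^{-1/3}dx\Big)^{-3},\qquad\beta:=\pa_x^{-1}\big((b_3/a_1)^{1/3}-1\big),
\]
so that $a_1(1+\beta_x)^3=b_3$. Let $\mc A_0h:=h(\ph,x+\beta)$ and $\mc A:=(1+\beta_x)\mc A_0=\pa_x\mc A_0\pa_x^{-1}$. The map $\mc A$ is symplectic. By the chain rule,
\begin{gather*}
\mc A^{-1}\mc L\mc A=\om\cdot\pa_\ph+b_3\pa_x^3+\pa_xb_1,\\
b_1:=\mc A_0^{-1}\big((a_1\beta_{xx})_x+a_0(1+\beta_x)+\om\cdot\pa_\ph\beta\big).
\end{gather*}
No further second order term appears, because its coefficient is a multiple of $\pa_x(a_1(1+\beta_x)^3)=0$.

Next let $m_3:=\la b_3\ra$, $\alpha:=\mc D_\om^{-1}(b_3/m_3)$, $\rho:=1+\om\cdot\pa_\ph\alpha$ and $Th:=h(\ph+\alpha(\ph)\om,x)$. Since $\om\cdot\pa_\ph T=\rho\,T\,\om\cdot\pa_\ph$,
\[
(m_3\rho T)^{-1}\mc A^{-1}\mc L\mc AT=\tom\cdot\pa_\ph+(1+d_3)\pa_x^3+\pa_xb_2,
\]
where $b_2:=T^{-1}(b_1/(m_3\rho))$ and $d_3:=T^{-1}(\rho^{-1}\Pi_\om(b_3/m_3))$.

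\subsection{Translation in space}

Let $\bar b(\ph)$ be the $x$-mean of $b_2-b_0$. Put $m_1:=\la\bar b\ra$ and $\mc Th:=h(\ph,x-m_3\mc D_\om^{-1}\bar b)$. Conjugation by $\mc T$ turns the last operator into $\mc L_1+\mc E_1$, where
\[
\mc L_1:=\mc L_0+(\tom-\om_0)\cdot\pa_\ph+m_1\pa_x+\pa_x\tilde b,\qquad\mc E_1:=d_3\pa_x^3+(\Pi_\om\bar b)\pa_x .
\]
Here $\tilde b:=\mc T^{-1}b_2-b_0-\bar b$ has zero $x$-mean. The quantities $\beta$, $\alpha$, $m_3-1$, $m_1$ and $\tilde b$ are small. Since its coefficients contain $\Pi_\om$, the operator $\mc E_1$ satisfies the bound in (iii).

\subsection{Reduction at the first order}\label{s3}

Let $\mc S:=I+\pi_0\mathfrak w\pa_x^{-1}$, with $\mathfrak w:=-\frac13\pa_x^{-1}\tilde b$. We have
\[
[\pa_x^3,\mc S]=\pi_0(3\mathfrak w_x\pa_x+3\mathfrak w_{xx}+\mathfrak w_{xxx}\pa_x^{-1}),
\]
and the first term cancels the first order part of $\pa_x\tilde b$. The other terms of $\mc L_1\mc S-\mc S(\mc L_1-\pa_x\tilde b)$ have order at most zero, and each contains a small factor. So $\mc S^{-1}\mc L_1\mc S$ equals $\mc L_0+(\tom-\om_0)\cdot\pa_\ph+m_1\pa_x$ up to a small matrix.

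We now conjugate by $\Phi_0$. By \eqref{N0} and Lemma \ref{lem:frame}(i),
\[
\mc L_2:=(\mc S\Phi_0)^{-1}\mc L_1\mc S\Phi_0=\tom\cdot\pa_\ph+\mc N_0+m_1\pa_x+\mc R_2,
\]
where $\mc R_2$ is small. Indeed the new terms are $\Phi_0^{-1}((\tom-\om_0)\cdot\pa_\ph\Phi_0)$ and $m_1\Phi_0^{-1}[\pa_x,\Phi_0]$. Setting $\mc C_2:=\mc AT\mc T\mc S\Phi_0$ and $\mc C_1:=m_3\rho\,\mc C_2$, we obtain
\begin{equation}\label{L2}
\mc C_1^{-1}\mc L\mc C_2=\mc L_2+\mc E_2 .
\end{equation}
Both $\mc E_2$ and its transpose satisfy the bound in (iii).

\subsection{Decoupling of the tangential directions}

We write $O(\mathfrak e)$ for functions and operators bounded as in (iii). Transposes refer to the bilinear pairing on functions on $\T^{\nu+1}$ with zero $x$-mean. We have
\begin{equation}\label{null}
\mc L\,\pa_{\ph_i}U=\pa_{\ph_i}F,\qquad\mc L^T\pa_x^{-1}=-\pa_x^{-1}\mc L,\qquad\big\la\mc W(\pa_{\ph_i}U,F)\big\ra=0 .
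\end{equation}
For the last identity, let $A_{ij}:=\mc W(\pa_{\ph_i}U,\pa_{\ph_j}U)$. Then $\la A_{ij}\ra=0$, as in Lemma \ref{lem:frame}(ii), and $\mc W(\pa_{\ph_i}U,\pa_x\nabla H(U))=-\pa_{\ph_i}H(U)$. By the first two identities,
\[
\om\cdot\pa_\ph A_{ij}=\mc W(\pa_{\ph_i}F,\pa_{\ph_j}U)+\mc W(\pa_{\ph_i}U,\pa_{\ph_j}F).
\]
Hence $A=\mc D_\om^{-1}(\om\cdot\pa_\ph A)+\Pi_\om A=O(\mathfrak e)$.

Define two $\nu$-tuples of functions,
\[
g:=\mc C_2^{-1}\pa_\ph U,\qquad g^*:=\mathsf C^{-1}\mc C_1^T\pa_x^{-1}\pa_\ph U .
\]
By \eqref{L2} and \eqref{null}, $\mc L_2g=O(\mathfrak e)$ and $\mc L_2^Tg^*=O(\mathfrak e)$. Since $(\rho T)^T=T^{-1}$, we also have
\[
A':=(g^*,g)=m_3\mathsf C^{-1}T^{-1}A=O(\mathfrak e).
\]

Let $e_\psi$ and $e_\eta$ be the basis vectors of the $\psi$ and $\eta$ coordinates. For $(\e,Z)=(0,0)$ we have $g=e_\psi$, and $(g^*,\cdot)$ is the coordinate $\eta$, by Lemma \ref{lem:frame}(ii). Put
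\[
G(\psi,\eta,v):=g\psi+v+e_\eta(g^*,e_\eta)^{-1}\big(\eta-(g^*,v)\big).
\]
Then $G-I$ is a finite sum of rank one operators, each with a small factor, and
\begin{equation}\label{gG}
(g^*,G(\psi,\eta,v))=A'\psi+\eta .
\end{equation}
Therefore $[\mc L_2,G]$ is a small matrix, and
\[
\mc L_3:=G^{-1}\mc L_2G=\tom\cdot\pa_\ph+\mc N_0+m_1\pa_x+\mc R_3
\]
with $\mc R_3$ small.

The $\psi$-columns of $\mc L_3-\tom\cdot\pa_\ph$ are $G^{-1}\mc L_2g=O(\mathfrak e)$. For the $\eta$-rows we use the identity
\[
(g^*,G\mc L_3h)=(g^*,\mc L_2Gh)=\tom\cdot\pa_\ph(g^*,Gh)+(\mc L_2^Tg^*,Gh).
\]
By \eqref{gG} it gives $(\mc L_3h)_\eta=\tom\cdot\pa_\ph h_\eta+O(\mathfrak e)h$. We collect these columns, these rows and $G^{-1}\mc E_2G$ in $\mc E$, and set $\mc B_i:=\mc C_iG$. This proves \eqref{triang}, (i) and the bound on $\mc E$. Item (ii) holds with $\varrho=T^{-1}(1/(m_3\rho))$.

Finally, $(g^*,\mc C_1^{-1}F)$ has zero average by \eqref{null}. So \eqref{gG} gives $\la(\mc B_1^{-1}F)_\eta\ra=-\la A'(\mc B_1^{-1}F)_\psi\ra$, which is the second bound in (iii). Every term of $\mc E$ contains $F$ or $\Pi_\om$, whence the last assertion. \qed

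\section{The Nash--Moser iteration}\label{sec:NM}

Fix $\sigma\ge r+4$ as in Proposition \ref{prop:red}, and let $s_1:=s_0+6\sigma$. Let $\sm\ge r(\tau+2)$ be a sufficiently large exponent, depending only on $\nu$. It absorbs the losses caused by small divisors and truncations. Put
\[
\sa:=4\sm+6,\qquad N_0:=\e^{-1/(\sa+1)},\qquad N_{n+1}:=N_n^{3/2}.
\]
Let $\mc L_\perp(Z):=\tom\cdot\pa_\ph+\operatorname{diag}(-i\Omega_j+im_1j)+\mc R$ be the normal block in \eqref{triang}.

We construct $Z_n$, matrices $\Psi_n,\mc R_n$ and numbers $r_{n,j}$, defined for $\xi$ in an open set $\mc O_n$, such that
\begin{equation}\label{conj}
\Psi_n^{-1}\mc L_\perp(Z_n)\Psi_n=\tom_n\cdot\pa_\ph+D_n+\mc R_n,\qquad D_n=\operatorname{diag}(-i\mu_{n,j}).
\end{equation}
Here $\tom_n=\tom(Z_n)$, $\mu_{n,j}=\Omega_j-m_1(Z_n)j+r_{n,j}$ and $\mu_{n,0}=0$. We start from $Z_0=0$, $\Psi_0=I$, $r_{0,j}=0$, and take for $\mc O_0$ the interior of the double of $\Xi_0$. Set $\mc G_0:=\Xi_0$ and
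\begin{multline}\label{Gn}
\mc G_{n+1}:=\big\{\xi\in\mc G_n:\ |\tom_n\cdot l-\mu_{n,j}+\mu_{n,k}|\ge2\gamma\la l\ra^{-\tau}\\
\text{for all nontrivial triples with }|l|,|j-k|\le N_n\big\}.
\end{multline}
Let $\mc O_{n+1}\subset\mc O_n$ be the $N_n^{-\tau-2}$-neighbourhood of $\mc G_{n+1}$.

\begin{theorem}[Nash--Moser]\label{thm:NM}
If $\e$ is small enough, depending on $\gamma$, the construction can be carried out for all $n$, and on $\mc O_n$:
\begin{enumerate}
\item[$(\mc P1)_n$] $\|F(Z_n)\|_{s_1}+|\mc R_n|_{s_1}\le N_n^{-\sa}$.
\item[$(\mc P2)_n$] For $n\ge1$,
\[
\|Z_n-Z_{n-1}\|_{s_1}+|\Psi_n-\Psi_{n-1}|_{s_1}+\sup_j\|r_{n,j}-r_{n-1,j}\|_{s_1}\le CN_{n-1}^{\sm-\sa}.
\]
\item[$(\mc P3)_n$] $B_n(s):=1+\|Z_n\|_{s+\sigma}+|\Psi_n|_{s+1}+|\mc R_n|_s\le C_sN_n^{2\sm+1}$ for all $s\ge s_1$.
\end{enumerate}
\end{theorem}

\begin{proof}
The case $n=0$ holds because $F(0)$ and $\mc R(0)$ are $O(\e)$. Assume the statements up to $n$, and write $N=N_n$. By $(\mc P2)$, $Z_n$ and $\Psi_n-I$ are small in the $s_1$-norm. By \eqref{asym}, the divisors in \eqref{Gn} have $\xi$-derivatives of size $O(N)$. So on $\mc O_{n+1}$ they are at least $\gamma\la l\ra^{-\tau}$ in modulus, and \eqref{dioN} holds. Dividing a truncated function or matrix by them costs a fixed power of $N$, in any norm.

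\smallskip
{\sc Step 1:} \emph{the torus.} Apply Proposition \ref{prop:red} at $Z_n$, and let $(g_1,g_2,g_3):=-\mc B_1^{-1}F(Z_n)$. Define successively
\begin{align*}
\eta&:=(\tom_n\cdot\pa_\ph)^{-1}\Pi_N(g_2-\la g_2\ra),\\
v&:=\Psi_n(\tom_n\cdot\pa_\ph+D_n)^{-1}\Pi_N\Psi_n^{-1}(g_3-M_3\eta),\\
\hat\om&:=\la\varrho\ra^{-1}\la g_1-M_1\eta-M_2v\ra,\\
\psi&:=(\tom_n\cdot\pa_\ph)^{-1}\Pi_N(g_1-M_1\eta-M_2v-\varrho\hat\om).
\end{align*}
Put $\hat Z:=\re\,(\Pi_N\mc B_2(\psi,\eta,v),\hat\om)$ and $Z_{n+1}:=Z_n+\hat Z$. The tame estimates and the smoothing by $\Pi_N$ give
\begin{equation}\label{Zhat}
\|\hat Z\|_{s_1}+\|(\psi,\eta,v)\|_{s_0+3\sigma}\le CN^{\sm-\sa},\qquad\|\hat Z\|_{s+\sigma}\le C_sN^\sm B_n(s).
\end{equation}

Since $F$ and its derivative are real, taking real parts is harmless. By \eqref{triang} and \eqref{conj}, $F(Z_{n+1})$ is the sum of the following terms:
\begin{itemize}
\item the quadratic Taylor remainder of $F$;
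\item the contributions of $\mc E(\psi,\eta,v)$, of $\la g_2\ra$ and of $\Psi_n\mc R_n\Psi_n^{-1}v$;
\item the errors caused by the truncations $\Pi_N$.
\end{itemize}
By $(\mc P3)_n$, every truncated function has $s$-norm at most $C_sN^{3\sm+1}$. Choosing $s$ large, depending only on $\nu$, makes the truncation errors $O(N^{-2\sa})$. In the same way a large $b$ gives $\mathfrak e=O(N^{-\sa})$ in Proposition \ref{prop:red}(iii). Then $(\mc P1)_n$ and \eqref{Zhat} yield
\begin{equation}\label{Fnew}
\|F(Z_{n+1})\|_{s_0}\le CN^{2\sm-2\sa}.
\end{equation}

\smallskip
{\sc Step 2:} \emph{the normal operator.} Let $\delta$ denote the increment from $Z_n$ to $Z_{n+1}$. By \eqref{conj},
\[
\Psi_n^{-1}\mc L_\perp(Z_{n+1})\Psi_n=\tom_{n+1}\cdot\pa_\ph+D'+\mc R',
\]
where $D':=D_n+\delta m_1\,\pa_x$ and
\[
\mc R':=\mc R_n+\Psi_n^{-1}\big(\delta\tom\cdot\pa_\ph\Psi_n+\delta m_1[\pa_x,\Psi_n]+\delta\mc R\,\Psi_n\big).
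\]
The maps $\tom-\om_0$, $m_1$ and $\mc R$ are small. So \eqref{Zhat} gives $|\mc R'|_{s_0}\le CN^{\sm-\sa}$ and $|\mc R'|_s\le C_sN^\sm B_n(s)$. The divisors have changed by $O(N^{1+\sm-\sa})$, so they are still at least $\frac\gamma2\la l\ra^{-\tau}$.

Let $[\mc R']$ be the diagonal part of $\la\mc R'\ra$. We solve
\[
\tom_{n+1}\cdot\pa_\ph X+[D',X]+\Pi_N\mc R'=[\mc R'],\qquad X=\Pi_NX,
\]
by dividing entry by entry. Put $\Psi_{n+1}:=\Psi_n(I+X)$ and $D_{n+1}:=D'+[\mc R']$. Then \eqref{conj} holds at step $n+1$, with
\[
\mc R_{n+1}:=(I+X)^{-1}\big((I-\Pi_N)\mc R'+\mc R'X-X[\mc R']\big).
\]
The matrix $X$ is truncated and is bounded by $\mc R'$ times a fixed power of $N$. Having included this power in $\sm$, we obtain $(\mc P2)_{n+1}$ and
\begin{equation}\label{Rnew}
|\mc R_{n+1}|_{s_0}\le CN^{2\sm-2\sa},\qquad B_{n+1}(s)\le C_sN^\sm B_n(s).
\end{equation}

\smallskip
{\sc Step 3:} \emph{closing the induction.} We have $\prod_{k\le n}N_k\le N_{n+1}^2$ and $C_s^{n+1}\le C_s'N_{n+1}$. So iterating the second bound in \eqref{Rnew} gives $(\mc P3)_{n+1}$. Also $\|F(Z_{n+1})\|_s\le C_sB_{n+1}(s)$. Note that $2\sm-2\sa=-\frac32\sa-3$. Interpolating \eqref{Fnew} and \eqref{Rnew} with the bounds at a large index, depending only on $\nu$, we get
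\[
\|F(Z_{n+1})\|_{s_1}+|\mc R_{n+1}|_{s_1}\le CN^{-\frac32\sa-2}\le N_{n+1}^{-\sa}
\]
for $\e$ small.
\end{proof}

\paragraph{Measure estimate.}
Choose cut-off functions $\chi_n$, supported in $\mc O_{n+1}$, equal to $1$ on $\mc G_{n+1}$, with $\|\chi_n\|_{C^r}\le CN_n^{r(\tau+2)}$. On $\Xi_0$ define
\[
\tom_\infty:=\tom_0+\sum_{n\ge0}\chi_n(\tom_{n+1}-\tom_n),\qquad\mu_j:=\mu_{0,j}+\sum_{n\ge0}\chi_n(\mu_{n+1,j}-\mu_{n,j}),
\]
and $d_{ljk}:=\tom_\infty\cdot l-\mu_j+\mu_k$. By $(\mc P2)$,
\[
\big\|d_{ljk}-(\om_0\cdot l-\Omega_j+\Omega_k)\big\|_{C^r}\le CN_0^{-1}L_{ljk}.
\]
On $\mc G_n$, the function $d_{ljk}$ differs from the corresponding divisor in \eqref{Gn} by $O(N_n^{1+\sm-\sa})$, which is less than $\gamma N_n^{-\tau}$. By induction, $\bigcap_n\mc G_n$ contains the set
\[
\mc G_\infty:=\{\xi\in\Xi_0:\ |d_{ljk}|\ge3\gamma\la l\ra^{-\tau}\ \text{for all nontrivial triples}\}.
\]

For small $\e$, Lemma \ref{lem:frame}(iv) allows us to apply Lemma \ref{lem:Russ} to $d_{ljk}/L_{ljk}$, with constants independent of $\gamma$ and of the triple. So each condition removes a set of measure at most $C(\gamma\la l\ra^{-\tau})^{1/(\nu+2)}$. For $j=k$ there is one condition for each $l$. For $j\ne k$, by \eqref{asym}, the removed set is empty unless $|j^3-k^3|\le C\la l\ra$. This leaves $O(\la l\ra)$ pairs, because $j^2+k^2\le2|j^3-k^3|$. Hence
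\begin{equation}\label{measure}
|\Xi_0\setminus\mc G_\infty|\le C\gamma^{1/(\nu+2)}\sum_{l\in\Z^\nu}\la l\ra^{-\nu-1}\le C'\gamma^{1/(\nu+2)},
\end{equation}
with $C'$ independent of $\gamma$.

\paragraph{Proof of Theorem \ref{thm:main} concluded.}
Let $\xi\in\mc G_\infty$ and $\bar s:=s_1$. The sequence $Z_n$ converges in $H^{\bar s}$ to a zero $Z_\infty=(U_\e-U_0,\om_\e-\om_0)$ of $F$, with $\|Z_\infty\|_{\bar s}\le CN_0^{-1}$. The vector $\om_\e=m_3\tom_\infty$ is diophantine. If $f\in C^\infty$, interpolation between $(\mc P2)$ and $(\mc P3)$ gives convergence in every $H^s$.

At $Z_\infty$ we have $\mc E=0$, and $\Psi_\infty:=\lim\Psi_n$ diagonalizes $\mc L_\perp$. So the linearized equation takes the form \eqref{linear}, in the time $t'=m_3(t+\alpha(\om_\e t))$. The Floquet exponents are $im_3\mu_j$. If $\Omega_j$ is not real, neither is $\mu_j$, for small $\e$, by Lemma \ref{lem:frame}(iii).

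Suppose that $\Omega_j$ is real. The solution of \eqref{linear} with $\eta=0$ and $v=e^{i\mu_jt'}e^{ijx}$ corresponds to
\[
h=\psi\cdot\pa_\ph U_\e+e^{i\mu_jt'}\mc A\mc T\tilde h_j,\qquad\tilde h_j:=\mc S\Phi_0G\Psi_\infty e^{ijx}.
\]
By \eqref{gG} and $A=0$, both terms are $\mc W$-orthogonal to the real vectors $\pa_\ph U_\e$. The maps $\mc A$ and $\mc T$ are real and symplectic. So the conserved quantity $\mc W(h,\bar h)$ equals $e^{-2t'\im\mu_j}\,\mc W(\tilde h_j,\overline{\tilde h_j})$.

The operators $\mc S$, $G$ and $\Psi_\infty$ tend to the identity in decay norm as $\e\to0$, and hence as operators on $H^{-1/2}$. Therefore $\mc W(\tilde h_j,\overline{\tilde h_j})=\mc W(h_j,\bar h_j)+o(1)/|j|$, uniformly in $j$ and $\ph$. By Lemma \ref{lem:frame}(iii) its modulus is bounded above and below in time. Hence $\mu_j$ is real.

If all the $\mu_j$ are real, the last equation in \eqref{linear} has a quasi-periodic particular solution, by the conditions with $k=0$ in $\mc G_\infty$. The homogeneous equation preserves every $|v_j|$. This is linear stability.

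Finally, given $\delta>0$, finitely many balls $\Xi_0$ cover $\Xi$ up to measure $\delta$. By \eqref{measure} we can choose $\gamma$ so that the total measure removed from them is less than $\delta$. For $\e$ small, depending on $\delta$, the conclusions hold on the remaining set, with $\|Z_\infty\|_{\bar s}\le\delta$. We let $\delta\to0$ slowly as $\e\to0$. \qed

\section{Small amplitude solutions}\label{sec:small}

We prove Theorem \ref{thm:small}, using the notation and numbering of the arXiv version of \cite{BBM}. As stated in Remark 9.9 there, condition \eqref{sites} is used only in Lemma 9.7. That lemma serves to prove Lemma 9.8, the measure estimate for the resonant sets $R_{ljk}$ with $j\ne k$ and $j^2+k^2\le C_0$.

These sets are sublevel sets of $a_{jk}+b_{ljk}\cdot\om+q_{jk}(\om)$. The function $q_{jk}$ and its Lipschitz constant tend to zero with the amplitude. Inserting the inverse of the twist matrix in the formulas of \cite{BBM}, we find, with $d:=j-k$,
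\[
ia_{jk}=d\Big(j^2+jk+k^2-\frac2{2\nu-1}\sum_{m=1}^\nu\bar\jmath_m^{\,2}\Big),\qquad
-i(b_{ljk})_m=l_m-\frac{2d}{(2\nu-1)\bar\jmath_m}.
\]

The proof of Lemma 9.8 uses $a_{jk}\ne0$ only to show that $|b_{ljk}|\ge\delta_1>0$ whenever $R_{ljk}$ is not empty. The measure estimate follows from this lower bound. We keep that argument when $a_{jk}\neq0$. When $a_{jk}=0$, the next lemma shows that $b_{ljk}\ne0$. Then $|b_{ljk}|\ge((2\nu-1)\max\bar\jmath_m)^{-1}$, and the estimate follows in the same way.

\begin{lemma}
If $j\ne k$, then $a_{jk}$ and $b_{ljk}$ do not both vanish.
\end{lemma}

\begin{proof}
Suppose they do. Then $\bar\jmath_m=2d/((2\nu-1)l_m)$, so the $|l_m|$ are distinct positive integers. Put $\rho:=(j+k)/d\in\mathbb Q$. Since $4(j^2+jk+k^2)=d^2(1+3\rho^2)$, the equation $a_{jk}=0$ becomes
\begin{equation}\label{arith}
1+3\rho^2=\frac{32}{(2\nu-1)^3}\sum_{m=1}^\nu\frac1{l_m^2}.
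\end{equation}

If $\nu\ge3$, the right hand side is less than $64/125$, which is impossible.

If $\nu=2$, the right hand side is less than $1$ unless one of the $|l_m|$ equals $1$. Call the other one $\ell$. Then \eqref{arith} reads $(9\ell\rho)^2=5\ell^2+32$. So $9\ell\rho$ is an integer whose square is $2$ modulo $5$, which is impossible.

If $\nu=1$, then \eqref{arith} reads $l_1^2+3(l_1\rho)^2=32$. So $l_1\rho$ is an integer, and $l_1^2$ is $2$ modulo $3$. This is impossible as well.
\end{proof}

This completes the proof of Theorem \ref{thm:small}.

\end{document}
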